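\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\db}{\bar\partial}
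\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sI}{s_{\mathrm{in}}}
\newcommand{\sO}{s_{\mathrm{out}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{BPS polynomials at fourth roots of unity and real rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arg\"uz and Bousseau conjectured that the BPS polynomials of the blow-up $S_n$ of $\PP^2$ at $n$ real points take the Welschinger invariants as values at $q=-1$, and they proved this for $n\le 6$. We prove a finer statement for every $n$. If all the points lie on the pseudo-line of a real cubic with an oval, the Welschinger invariant splits into two parts, according to the parity of the number of solitary nodes inside the oval. The sum of the two parts is the value of the BPS polynomial at $q=-1$, and their difference is its value at $q=\sqrt{-1}$. Both identities come from a homeomorphism between the real locus of a relative compactified Jacobian and a complex manifold of theta characteristics. We construct it by rotating singular monopoles on a three-torus.
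\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
The BPS polynomials of a surface, introduced in \cite{AB}, are defined by counting complex curves of all genera. Welschinger invariants \cite{We} are signed counts of real curves of genus zero. The main theorem of \cite{AB} says that the first specialize to the second at $q=-1$ on blow-ups of $\PP^2$ in at most six points.

We strengthen this theorem in three ways. We remove the bound on the number of points, which proves \cite[Conjecture B]{AB}. We show that the values at $q=\pm i$ also count real rational curves. Finally, we lift both equalities of numbers to a homeomorphism between a real moduli space and a complex one.

\subsection{BPS polynomials}
Let $S_n$ be the blow-up of $\PP^2$ at $n$ distinct real points, and let $\beta=dH-\sum_{i=1}^n a_iE_i$ be a class with $m_\beta:=c_1(S_n)\cdot\beta-1\ge0$. Set
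\[
GW_{g,\beta}=\int_{[\Mb_{g,m_\beta}(S_n,\beta)]^{\vir}}(-1)^g\lambda_g\prod_{j=1}^{m_\beta}\mathrm{ev}_j^*(\mathrm{pt}).
\]
We use \cite[Lemma 3.3]{AB} as the definition of the BPS polynomial:
\begin{equation}\label{eq_bps}
BPS^{S_n}_\beta(q)=\Big(2\sin\frac u2\Big)^{1-m_\beta}\sum_{g\ge0}GW_{g,\beta}\,u^{2g-1+m_\beta},\qquad q=e^{iu}.
\end{equation}
We write $W_\beta^{S_n}$ for the Welschinger invariant with $m_\beta$ real point conditions. It counts real rational curves for a generic real almost complex structure, with a factor $-1$ for each solitary node. Neither invariant depends on the position of the blown-up points.

\subsection{BPS polynomials and real rational curves}
Fix a smooth real plane cubic $D$ whose real part consists of a pseudo-line and an oval, and let $L\subset\RR\PP^2$ be the closed disc bounded by the oval. Choose $N=n+m_\beta$ general points $p_1,\dots,p_N$ on the pseudo-line, and take for $S_n$ the blow-up at $p_1,\dots,p_n$. Let $\mathcal R_\beta$ be the set of real rational curves of class $\beta$ through $p_{n+1},\dots,p_N$. It is finite.

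For a real curve $C$, let $s(C)$ be the sum of the intersection numbers $b\cdot\bar b$ over all pairs $\{b,\bar b\}$ of distinct conjugate branches at real points of $C$. If $C$ is nodal, this is the number of solitary nodes. Write $s=\sI+\sO$, where $\sI$ is the contribution of the points of $L$. Each $C\in\mathcal R_\beta$ has an integer weight $w(C)$ (Definition \ref{def_w}), which equals $(-1)^{s(C)}$ if $C$ is immersed. For $m_\beta\ge1$, all curves in $\mathcal R_\beta$ are immersed. Put
\[
W^+_\beta=\sum_{\sI(C)\text{ even}}w(C),\qquad W^-_\beta=\sum_{\sI(C)\text{ odd}}w(C).
\]

\begin{mainthm}\label{thm_A}
For every $n\ge0$ and every $\beta$ with $m_\beta\ge0$,
\[
BPS^{S_n}_\beta(-1)=W_\beta^++W_\beta^-=W^{S_n}_\beta,\qquad BPS^{S_n}_\beta(\pm i)=W_\beta^+-W_\beta^- .
\]
In particular, if $m_\beta\geq 1$, then
\[
BPS^{S_n}_\beta(\pm i)=\sum_{C\in\mathcal R_\beta}(-1)^{\sO(C)}.
\]
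\end{mainthm}

For the class $2c_1(S_6)$ computed in \cite{AB}, the values at $q=1,i,-1$ are $3240$, $1720$ and $1000$. No point of the unit circle with $q^4\ne1$ can give a signed count of the curves in $\mathcal R_\beta$ for all $\beta$; see Example \ref{ex_cubic}.

\subsection{Real sheaves and theta characteristics}
Let $B$ be the space of curves of class $\beta$ that pass through $p_{n+1},\dots,p_N$ and do not contain $D$. All of them are integral. If $B$ is not empty, it is an affine space whose dimension is the arithmetic genus $g_\beta$ of $\beta$. Let $\pi:M\to B$ be the relative compactified Jacobian, whose fibre $\Jb_C$ parametrizes the torsion-free sheaves $F$ of rank one on $C$ with $\chi(F)=0$. The variety $M$ is smooth of dimension $2g_\beta$.

It has two involutions. Complex conjugation $c$ is antiholomorphic, with fixed locus $M(\RR)$. The duality $\iota(F)=\mathcal Hom(F,\omega_C)$ is holomorphic, and its fixed locus $\Theta$ is the manifold of theta characteristics. We have $\Theta=\Theta^+\sqcup\Theta^-$, according as $h^0(F)$ is even or odd. The restriction of a real sheaf to $L$ gives a decomposition $M(\RR)=M(\RR)^+\sqcup M(\RR)^-$, defined in \S\ref{sec_real}.

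\begin{mainthm}\label{thm_B}
There is a homeomorphism $r:M\to M$ with $r^4=\mathrm{id}$ and $r\circ c=\iota\circ r$. It maps $M(\RR)^\pm$ onto $\Theta^\pm$.
\end{mainthm}

Throughout, $e$ is the Euler characteristic with compact supports. In Proposition \ref{prop_real} we show that $e(M(\RR)^\pm)=(-1)^{g_\beta}W_\beta^\pm$. Theorem \ref{thm_A} then follows from Theorem \ref{thm_B} and the next result.

\begin{mainthm}\label{thm_C}
We have
\[
e(\Theta^+)+e(\Theta^-)=(-1)^{g_\beta}BPS^{S_n}_\beta(-1),\qquad
e(\Theta^+)-e(\Theta^-)=(-1)^{g_\beta}BPS^{S_n}_\beta(\pm i).
\]
\end{mainthm}

These values of $q$ appear for a simple reason. A curve of genus $h$ enters the BPS polynomial through $(2-q-q^{-1})^h$. At $q=-1$ this is $4^h$, the number of its theta characteristics. At $q=\pm i$ it is $2^h$, the number of even ones minus the number of odd ones.

\subsection{Related works}
The closest earlier result is \cite[Theorem D]{AB}, which is the identity $BPS^{S_n}_\beta(-1)=W^{S_n}_\beta$ for $n\le6$. Its proof uses floor diagrams, a method that Ding and Hu \cite{DiHu} extended to higher genus. The toric case rests on \cite{Mi,BG,Bo}. We use neither floor diagrams nor tropical geometry.

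Counting rational curves by Euler characteristics of compactified Jacobians is an idea of Yau and Zaslow, developed in \cite{Be,FGS}. Its real version is due to G\"ottsche--Shende \cite{GS} and Kharlamov--R\u{a}sdeaconu \cite{KR}, and \S\ref{sec_real} adapts their argument. Welschinger weights of non-nodal curves are studied in \cite{IKS2,Shu}. Signs that involve only some of the solitary nodes occur in \cite{IKS1,IKS3}. Refinements of real counts by a quantum index are studied in \cite{Mi2,IS}. A relation between BPS numbers and Severi varieties, on the sheaf side, appears in \cite{Sh}.

The correspondence between singular monopoles and bundles with a meromorphic automorphism is due to Charbonneau--Hurtubise \cite{CH} and Mochizuki \cite{Mo}. Rains \cite{Ra} relates sheaves on anticanonical surfaces to symmetric difference equations, and Lemma \ref{lem_cayley} is an elementary case of his dictionary. That a hyperk\"ahler rotation can make a real structure holomorphic is familiar for K3 surfaces \cite{DIK} and Higgs bundles \cite{BaSc}. What makes it useful here is that the rotated space is $M$ again.

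\section{Curves through points on a cubic}\label{sec_curves}

In this section we describe $B$ and $M$. We then construct a local deformation of the surface, which will reduce all later computations to nodal curves.

We write $S=S_n$ and $m=m_\beta$, and we denote the strict transform of $D$ by the same letter. Let $\Omega$ be a real meromorphic $2$-form on $S$ with divisor $-D$. We take a real flex $O$ as the origin of $D$, so that the pseudo-line is a subgroup. \emph{General} means outside a proper Zariski closed subset of $D^N$ that depends on $\beta$. In particular we assume
\begin{equation}\label{eq_general}
\sum_{i=1}^N k_ip_i\ne0\quad\text{for all integers $k_i$ with }0<\max|k_i|\le 2|d|+2 .
\end{equation}
Put $a_i=1$ for $i=0$ and for $n<i\le N$, and put $p_0=-\sum_{i=1}^Na_ip_i$. Then $p_0$ lies on the pseudo-line and $\sum_{i=0}^Na_i=3d$.

\subsection{The linear system}

\begin{lemma}\label{lem_integral}
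Every $C\in B$ is integral, and $C|_D=p_0+p_{n+1}+\dots+p_N$. If $B\neq\emptyset$ and $\beta$ is none of the $E_j$, then $d\ge1$, $0\le a_i\le d$, and the $2N+2$ points $\pm p_0,\dots,\pm p_N$ are distinct.
\end{lemma}

\begin{proof}
Since $C\cdot D=m+1$, the formula for $C|_D$ is Abel's theorem. If $C$ is not integral, it has an irreducible component $C'$ with $C'|_D=\sum_{i\in I}p_i$ for some $I\subset\{n+1,\dots,N\}$. Write its class as $d'H-\sum a_i'E_i$. Either $C'=E_j$ or $0\le a_i'\le d'\le d$. We have $\sum a'_ip_i+\sum_{i\in I}p_i=0$ and $3d'=\sum a_i'+|I|$. By \eqref{eq_general} the class of $C'$ is zero, which is absurd. The bounds on $d$ and $a_i$ follow from integrality. The last claim follows from \eqref{eq_general}, because $\sum_{i\ge1}a_i\ge2$.
\end{proof}

A genus zero stable map cannot cover $D$. So every genus zero stable map of class $\beta$ through the $m$ points is the normalization of a curve in $B$.

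Let $\Gamma\subset H^0(S,\beta)$ be the space of sections vanishing at $p_{n+1},\dots,p_N$. Let $\Gamma_0=H^0(S,\beta+K_S)$ be the subspace of those vanishing on $D$. Thus $B=\PP(\Gamma)\setminus\PP(\Gamma_0)$. As $S$ is rational, for any curve $C=\{G=0\}$ in $\PP(\Gamma)$ the residue is an isomorphism
\begin{equation}\label{eq_res}
\Gamma_0\longrightarrow H^0(\omega_C),\qquad G'\longmapsto\Res(G'\Omega/G).
\end{equation}
If $B\ne\emptyset$, then $\Gamma_0$ is a hyperplane in $\Gamma$. Hence $B$ is an affine space of dimension $g_\beta$, and $T_CB=H^0(\omega_C)$.

Let $\nu:\tC\to C$ be the normalization, and let $V_h\subset B$ be the locus of curves of geometric genus $h$. The subspace $H^0(\omega_{\tC})\subset H^0(\omega_C)$ consists of the sections that lie locally in the conductor. It contains the tangent space of $V_h$ at a general point \cite{DH}, so
\begin{equation}\label{eq_severi}
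\dim V_h\le h .
\end{equation}

\begin{lemma}\label{lem_immersed}
If $m\ge1$, the rational curves in $B$ are immersed.
\end{lemma}

\begin{proof}
Since the points are general, such a curve deforms when $p_N$ moves along $D$ and the other points stay fixed. This gives a section of the normal sheaf of $\nu$ modulo torsion. It vanishes at $p_{n+1},\dots,p_{N-1}$. It does not vanish at $p_N$, because $C$ is transverse to $D$. The degree of this line bundle is $m-1$ minus the number of zeros of $d\nu$, so $d\nu$ has no zeros.
\end{proof}

\subsection{The relative compactified Jacobian}
The map $\pi:M\to B$ is projective and flat, with fibres of dimension $g_\beta$ \cite{AIK,AK}. Let $S'$ be the blow-up of $S$ at $p_{n+1},\dots,p_N$. Then $M$ is open in the moduli space of simple sheaves on $S'$, and $K_{S'}|_C=\cO_C(-p_0)$. Therefore
\[
\mathrm{Ext}^2_{S'}(F,F)=\mathrm{Hom}(F,F(-p_0))^\vee=0,
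\]
and $M$ is smooth. So are the fixed loci $M(\RR)$ and $\Theta$.

The parity of $h^0(F)$ is constant in families of theta characteristics on integral curves. Indeed, the direct image of $F$ under a finite map to $\PP^1$ has a nondegenerate quadratic form with values in $\omega_{\PP^1}$, and Mumford's theorem \cite{Mu} applies.

\subsection{Regluing a neighbourhood of a curve}

\begin{lemma}\label{lem_reglue}
Let $C\in B$ and let $x\in C\setminus D$ be a smooth point. There are almost complex structures $J_\epsilon$ on $S$, for $\epsilon$ near $0\in\CC^K$, with the following properties. They are standard for $\epsilon=0$, and for all $\epsilon$ they are standard outside a given neighbourhood of $x$. On a neighbourhood of $C$ they define a holomorphic family of complex surfaces $S_\epsilon$. Moreover:
\begin{itemize}
\item[i)] The curves in $S_\epsilon$ that are close to $C$ and pass through $p_{n+1},\dots,p_N$ form a smooth family of manifolds $B_\epsilon$, with $T_{C'}B_\epsilon=H^0(\omega_{C'})$.
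\item[ii)] The relative compactified Jacobians $M_\epsilon$ over $B_\epsilon$ form a smooth family.
\item[iii)] For almost every $\epsilon\in\CC^K$, and for almost every $\epsilon\in\RR^K$, the curves of geometric genus $h$ in $B_\epsilon$ form a set of dimension at most $h$. The non-nodal ones form a set of dimension less than $h$.
\end{itemize}
If $C$ and $x$ are real, the construction commutes with complex conjugation.
\end{lemma}

\begin{proof}
Choose a bidisc at $x$ with coordinates $(z,w)$ in which $C=\{w=0\}$ and $\Omega=dz\wedge dw$. Choose them real if $C$ and $x$ are real. Let $\chi_1(z)$ and $\chi_2(w)$ be radial cutoff functions equal to $1$ near $0$, and put $f_\epsilon=\sum_{k=1}^K\epsilon_kz^{-k}$. Define $J_\epsilon$ by requiring that $dz$ and $dw-\chi_2f_\epsilon\db\chi_1$ have type $(1,0)$. Where $\chi_2=1$, we have the holomorphic coordinates $(z,w-\chi_1f_\epsilon)$ for $z\ne0$, and $(z,w+(1-\chi_1)f_\epsilon)$. So $S_\epsilon$ is obtained by regluing along $(z,w)\mapsto(z,w+f_\epsilon(z))$. This map preserves $\Omega$.

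We have $\cO_C(C)(-p_{n+1}-\dots-p_N)=\omega_C(p_0)$. This line bundle has no $H^1$, and it has the same sections as $\omega_C$. This proves i). The family $M_\epsilon$ is flat over $\CC^K$ and its central fibre is smooth, which proves ii).

The tangent space at $C$ of the total space $\bigcup_\epsilon B_\epsilon$ is $H^0(\omega_C(p_0+Kx))$, where the principal part at $x$ records $\epsilon$. For large $K$ it surjects onto the spaces $T^1$ of the singular points of $C$. So the total space is smooth over the product of their versal deformations. In that product, the locus with total $\delta$-invariant $\delta$ has codimension $\delta$, and its general members are nodal \cite{DH}. Hence iii) holds outside a countable union of locally closed analytic subsets of $\CC^K$ of positive codimension. Such a union meets $\RR^K$ in a set of measure zero.
\end{proof}

We fix a holomorphic trivialization of the family $B_\epsilon$, real when $C$ is real. In this way a small ball about $C$ in $B$ is regarded as a subset of every $B_\epsilon$.

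\section{Welschinger invariants and real sheaves}\label{sec_real}

In this section we define $M(\RR)^\pm$ and express $W^\pm_\beta$ through their Euler characteristics.

Every real curve in $B$ has the smooth real point $p_0$. So a point of $M(\RR)$ is a sheaf $F$ with a real structure, unique up to isomorphism. Its support is disjoint from the oval $\partial L$. Near $L$, choose a real locally free resolution $0\to F_1\to F_0\to F\to0$. The real parts of $F_0$ and $F_1$ are trivial on the disc $L$, so the map between them restricts to a loop $\partial L\to GL_k(\RR)$. Let
\[
o(F)\in\pi_1(SO)=\ZZ/2
\]
be its stable class. It does not depend on the resolution, it is constant in flat families, and it is additive over the components of $\mathrm{Supp}(F)\cap L$. We define $M(\RR)^+$ by $o=0$ and $M(\RR)^-$ by $o=1$. The same definition applies to $M_\epsilon(\RR)$ when the regluing takes place outside $L$.

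\begin{definition}\label{def_w}
The \emph{weight} of $C\in\mathcal R_\beta$ is $w(C)=(-1)^{g_\beta}e(\Jb_C(\RR))$.
\end{definition}

For a real rational curve $C$, the set $\nu(\tC(\RR))$ is connected, meets the pseudo-line and avoids the oval. So it is disjoint from $L$, and all branches of $C$ at points of $L$ are non-real.

\begin{lemma}\label{lem_fibres}
Let $C$ be a real curve in $B$ or in $B_\epsilon$.
\begin{itemize}
\item[i)] If $\tC$ has positive genus, every connected component of $\Jb_C(\RR)$ has $e=0$.
\item[ii)] If $C$ is rational and nodal, the part of $\Jb_C(\RR)$ where $o\equiv\sI(C)$ has $e=(-1)^{g_\beta+s(C)}$. The other part has $e=0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The map $\Pic^0(C)(\RR)\to\Pic^0(\tC)(\RR)$ is a submersion. So the identity component of the source contains a line bundle $\mathcal L$ with $\nu^*\mathcal L$ nontrivial. Pulling back to $\tC$ modulo torsion shows that $F\mapsto F\otimes\mathcal L$ has no fixed point. This map is homotopic to the identity, and we apply the Lefschetz fixed point theorem.

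ii) Stratify $\Jb_C(\RR)$ by the set of nodes at which $F$ is locally free. Each stratum is a product. It has a factor $\RR^*$ for each non-solitary real node in this set, a factor $S^1$ for each solitary node, and a factor $\CC^*$ for each conjugate pair. Only the strata without factors $S^1$ or $\CC^*$ have components with $e\neq0$. If there are $k$ non-solitary real nodes, these strata contribute $(1-2)^k=(-1)^{g_\beta+s(C)}$.

On them, $F$ is not locally free at any solitary node $\xi^2+\eta^2=0$. There it is presented by $\left(\begin{smallmatrix}\xi&-\eta\\ \eta&\xi\end{smallmatrix}\right)$, which generates $\pi_1(SO)$. Hence $o(F)\equiv\sI(C)$.
\end{proof}

\begin{proposition}\label{prop_real}
We have $e(M(\RR)^\pm)=(-1)^{g_\beta}W^\pm_\beta$ and $W_\beta^++W_\beta^-=W^{S_n}_\beta$. If $C\in\mathcal R_\beta$ is immersed, then $w(C)=(-1)^{s(C)}$.
\end{proposition}

\begin{proof}
Let $C\in\mathcal R_\beta$. Apply Lemma \ref{lem_reglue} at a point of $\nu(\tC(\RR))$ that lies on no other rational curve of $B$. Choose a small closed ball about $C$ in $B(\RR)$ that contains no other rational curve, and whose boundary is transverse to $\pi|_{M(\RR)}$. Its preimage in $M_\epsilon(\RR)^\pm$ is a compact manifold with boundary, whose diffeomorphism type is the same for all small real $\epsilon$.

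Take $\epsilon$ general, so that the real rational curves $C'$ in the ball are nodal. The solitary nodes of $C'$ in $L$ are the real intersection points of the deformations of pairs of conjugate branches of $C$. The non-real intersection points come in pairs, so $\sI(C')\equiv\sI(C)$. We now integrate the Euler characteristics of the fibres over the ball, for $\epsilon$ and for $0$. By Lemma \ref{lem_fibres},
\begin{equation}\label{eq_w}
w(C)=\sum_{C'}(-1)^{s(C')},
\end{equation}
and the part of $\Jb_C(\RR)$ where $o\not\equiv\sI(C)$ has $e=0$. Integrating over all of $B(\RR)$ gives the first claim.

Next make these perturbations for all $C\in\mathcal R_\beta$ at once, each with support disjoint from the other curves. We obtain a real tame almost complex structure $J$ on $S$. By Gromov compactness, every real genus zero $J$-holomorphic stable map of class $\beta$ through the $m$ points is close to some $C\in\mathcal R_\beta$. So these maps are exactly the normalizations of the curves $C'$. They are immersions with nodal image. They are regular, since the normal bundle twisted down by the $m$ points is $\cO(-1)$. They therefore persist, with their signs, under a further generic perturbation of $J$. Summing \eqref{eq_w} gives the second claim.

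If $C$ is immersed, it is itself regular. Then there is a single $C'$, and $s(C')\equiv s(C)$ by the argument used for $\sI$.
\end{proof}

\section{BPS polynomials and theta characteristics}\label{sec_theta}

In this section we prove Theorem \ref{thm_C}. A distance function on $B$ localizes both sides to the same finite set of curves. We then compare the local terms.

\subsection{Localization of the lambda class}
Let $\Mb_g$ be the space of genus $g$ stable maps $f:\Sigma\to S$ of class $\beta$, with $m$ marked points mapping to $p_{n+1},\dots,p_N$. Then $GW_{g,\beta}$ is the integral over $[\Mb_g]^\vir$ of the Euler class of the bundle with fibre $H^1(\cO_\Sigma)$.

Choose a Hermitian product on $\Gamma$. For $C=\{G=0\}$ in $\PP(\Gamma)$, use \eqref{eq_res} to define $\sigma_C\in H^0(\omega_C)^\vee=H^1(\cO_C)$ by
\[
\sigma_C\big(\Res(G'\Omega/G)\big)=\langle G',G\rangle/\langle G,G\rangle .
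\]
The image cycle of $f\in\Mb_g$ is a curve $C\in\PP(\Gamma)$. Thus $f\mapsto f^*\sigma_C\in H^1(\cO_\Sigma)$ is a continuous section of our bundle. We call it $\sigma$.

\begin{lemma}\label{lem_boundary}
The section $\sigma$ does not vanish at any map whose image contains $D$.
\end{lemma}

\begin{proof}
Some component of $\Sigma$ maps onto $D$. So the image of the trace map $H^0(\omega_\Sigma)\to H^0(\omega_C)$ contains the image of $H^0(\omega_D)$. The latter is spanned by $\Res(G\Omega/G)$, on which $\sigma_C$ takes the value $1$.
\end{proof}

If $B=\emptyset$, it follows that all $GW_{g,\beta}$ vanish, and Theorem \ref{thm_C} holds. Assume now that $B\ne\emptyset$. Fix a Hermitian product on $\Gamma_0$ and a point $b_0=[G_0]\in B$. Extend the product to $\Gamma$ so that $G_0$ is a unit vector orthogonal to $\Gamma_0$. On $B=G_0+\Gamma_0$ we then have
\[
\sigma_C=\partial\log(1+\mu),\qquad\text{where }\mu(b)=|b-b_0|^2 .
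\]

\begin{definition}
A curve $C\in B$ is \emph{critical} if $\partial\mu$ vanishes on $H^0(\omega_{\tC})\subset T_CB$.
\end{definition}

\begin{lemma}\label{lem_critical}
\begin{itemize}
\item[i)] The images of the zeros of $\sigma$ are critical curves, and the normalization of a critical curve is a zero of $\sigma$.
\item[ii)] The critical points of $\mu\circ\pi$ on $\Theta$ lie over critical curves.
\item[iii)] For general $b_0$ there are finitely many critical curves.
\end{itemize}
\end{lemma}

\begin{proof}
i) If $f$ has image $C\in B$, then $\tC$ is the normalization of a component of $\Sigma$. So the image of the trace map contains $H^0(\omega_{\tC})$, with equality when $f=\nu$.

ii) The function $\mu\circ\pi$ is $\iota$-invariant, so a critical point $F$ on $\Theta$ is also critical on $M$. It remains to recall from \cite{FGS} that the image of $d\pi_F$ contains $H^0(\omega_{\tC})$. Indeed, $F$ extends over a first order deformation of $C$ as soon as it does so locally. Locally, $F$ is the cokernel of a square matrix whose determinant is an equation of $C$. So $F$ extends if the variation of the equation lies in the ideal of submaximal minors, and this ideal contains the conductor \cite{FGS}.

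iii) Let $\Lambda\subset T^*B$ be the set of pairs $(b,\xi)$ such that $\xi$ vanishes on $H^0(\omega_{\tC_b})$. By \eqref{eq_severi} it is constructible of dimension at most $g_\beta$. Critical curves correspond to the points of the fibre over $b_0$ of the semialgebraic map
\begin{equation}\label{eq_sard}
\Lambda\to B,\qquad(b,\xi)\mapsto b-\bar\xi .
\end{equation}
A general fibre of this map is finite.
\end{proof}

Fix a general $b_0$. By Lemmas \ref{lem_boundary} and \ref{lem_critical}, $GW_{g,\beta}$ is a sum over the critical curves $C$ of localized Euler classes $GW_g(C)$. Let $P_C$ be the series obtained from the $GW_g(C)$ by formula \eqref{eq_bps}.

The function $\mu\circ\pi$ on $\Theta^\pm$ is proper and bounded below, and its critical set is compact. Let $e^\pm_C$ be the index of its gradient along the part of the critical set over $C$. By the Poincar\'e--Hopf theorem,
\begin{equation}\label{eq_local}
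BPS^{S_n}_\beta(q)=\sum_CP_C,\qquad e(\Theta^\pm)=\sum_Ce_C^\pm .
\end{equation}
The definitions of $P_C$ and $e^\pm_C$, and parts i) and ii) of Lemma \ref{lem_critical}, only involve a neighbourhood of $C$. They apply equally to curves in $B_\epsilon$.

\subsection{The contribution of a nodal curve}
Let $C$ be a nodal curve of geometric genus $h$ in $B$ or $B_\epsilon$. It has $\delta=g_\beta-h$ nodes. The residues at the nodes give a surjection $H^0(\omega_C)\to\CC^\delta$ with kernel $H^0(\omega_{\tC})$. So the smoothing parameters $v_1,\dots,v_\delta$ of the nodes are part of a coordinate system, and $V_h=\{v=0\}$. The curve $C$ is critical if and only if $\partial\mu=\sum c_j\,dv_j$ at $C$ for some $c_j\in\CC$. We call it \emph{nondegenerate} if all $c_j$ are nonzero and $C$ is a Morse critical point of $\mu|_{V_h}$.

\begin{proposition}\label{prop_nodal}
Let $C$ be a nondegenerate nodal critical curve of geometric genus $h$, and let $k$ be its Morse index on $V_h$. Then
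\[
P_C=(-1)^{h+k}(2-q-q^{-1})^h,\qquad e_C^++e_C^-=(-1)^{\delta+k}4^h,\qquad e_C^+-e_C^-=(-1)^{\delta+k}2^h .
\]
\end{proposition}

\begin{proof}
Let $F$ be a theta characteristic on $C$, and let $I$ be the set of nodes where it is not locally free. Near $F$, the map $\Theta\to B$ is the branched cover $v_j=w_j^2$, $j\in I$ \cite{Co,Ja}. As all $c_j$ are nonzero, $F$ is a critical point if and only if $I$ contains every node. This means that $F=\nu_*\theta$ for a theta characteristic $\theta$ on $\tC$. The Hessian at $F$ is the direct sum of that of $\mu|_{V_h}$ and that of $2\,\mathrm{Re}\sum c_jw_j^2$. It is nondegenerate of index $k+\delta$. There are $4^h$ choices of $\theta$, and the even ones outnumber the odd ones by $2^h$. This gives $e_C^\pm$.

Now let $f:\Sigma\to C$ be a zero of $\sigma$. Suppose that the two branches at the $j$-th node are joined in $\Sigma$, by a node or by a contracted subcurve. Then $\omega_\Sigma$ has a section whose trace has a nonzero residue at this node and at no other. This contradicts $c_j\ne0$. So $\Sigma$ consists of $\tC$ and of connected contracted subcurves, each attached at a single point.

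Extend the immersion $\nu$ to a local isomorphism from a surface $U$ in which $\tC$ is embedded. The normal bundle $\mathcal N$ of $\tC$ has degree $2h-1+m$, so $H^1(\mathcal N)=0$. The deformations of $\tC$ in $U$ therefore form a smooth family $\mathcal C\to V'$ with $TV'=H^0(\mathcal N)$.

A deformation of $f$ lifts to $U$, and its image divisor defines a map from its base to $V'$. The deformation factors through $\mathcal C$ scheme-theoretically. Indeed, the equation of the image pulls back to zero away from the contracted subcurves. It then vanishes along them too, by induction on the length of an Artinian base, because they are connected, reduced and proper.

Thus, if we forget the markings, the space of stable maps near $f$ is the space $\Mb_g(\mathcal C/V',1)$ of degree one maps to the fibres of $\mathcal C$. Since $H^0(f^*\mathcal N)=TV'$, the sequence $0\to T_{\mathcal C/V'}\to T_U\to\mathcal N\to0$ shows that the two virtual classes differ by the Euler class of $H^1(f^*\mathcal N)$. The point conditions cut out $V_h\subset V'$ transversally. They also impose one divisor condition of degree one for each marking, which contributes $1$ by the divisor equation.

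The section $\sigma$ takes values in the subbundle $H^1(\cO_{\tC})=T^*V_h$ of $H^1(\cO_\Sigma)$, where it is a positive multiple of $\partial(\mu|_{V_h})$. For the complex orientation of $T^*V_h$, its index is $(-1)^{h+k}$. Writing $\mathrm{Eul}$ for the Euler class, we get
\[
GW_g(C)=(-1)^{h+k}\int_{[\Mb_g(\tC,1)]^\vir}\mathrm{Eul}\big(H^1(f^*\mathcal N)\big)\,\mathrm{Eul}\big(H^1(\cO_\Sigma)/H^1(\cO_{\tC})\big).
\]
The integral $I_g$ on the right is the degree one contribution of a curve with normal bundle $\mathcal N\oplus\cO$ in a threefold. Pandharipande's formula \cite{Pa} states that
\[
\sum_{g\ge h}I_g\,u^{2g-2h}=\left(\frac{\sin(u/2)}{u/2}\right)^{\deg\mathcal N}.
\]
Hence $P_C=(-1)^{h+k}(2\sin(u/2))^{2h}$, as claimed.
\end{proof}

\subsection{Proof of Theorem \ref{thm_C}}
By \eqref{eq_local}, it is enough to show that for each critical curve $C$ the series $P_C$ is a Laurent polynomial in $q$ with
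\begin{equation}\label{eq_claim}
e_C^++e_C^-=(-1)^{g_\beta}P_C(-1),\qquad e_C^+-e_C^-=(-1)^{g_\beta}P_C(\pm i).
\end{equation}
Proposition \ref{prop_nodal} gives this for nondegenerate nodal curves.

In general, apply Lemma \ref{lem_reglue} to $C$, and choose a small closed ball about $C$ containing no other critical curve. Take $\epsilon$ near $0$ and $b_0'$ near $b_0$, and use the function $|b-b_0'|^2$ on the ball in $B_\epsilon$. Criticality is a closed condition in $(b,\epsilon,b_0')$, by Lemma \ref{lem_critical} i) and the properness of the spaces of stable maps of genus at most $g_\beta$. So no critical curve appears on the boundary of the ball.

The total localized Euler class over the ball is therefore constant in $(\epsilon,b_0')$, in every genus. Here we use deformation invariance of the virtual class in a holomorphic family; see \cite{Par} for the analytic setting. The total indices on $\Theta^\pm$ are constant too, by Lemma \ref{lem_reglue} ii) and Lemma \ref{lem_critical} ii).

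Choose $\epsilon$ as in Lemma \ref{lem_reglue} iii), and form the set $\Lambda$ for $B_\epsilon$. The pairs $(b,\xi)\in\Lambda$ for which the curve is not nodal, or $\xi=\sum c_j\,dv_j$ has a zero coefficient, form a set of dimension less than $g_\beta$. By Sard's theorem, we can choose $b'_0$ outside the image of this set under \eqref{eq_sard}, and a regular value on its complement. Then all critical curves in the ball are nodal and nondegenerate. Summing Proposition \ref{prop_nodal} over them proves \eqref{eq_claim}. \qed

\section{Rotating monopoles on a three-torus}\label{sec_monopoles}

In this section we prove Theorem \ref{thm_B}. We identify $M$ with a set of monopoles on a flat three-torus, in such a way that $c$ and $\iota$ are induced by reflections in two perpendicular planes. A quarter turn exchanges these planes.

If $B=\emptyset$ there is nothing to prove. If $\beta=E_j$, then $M$ is a single point, with $o=h^0=0$. We exclude these cases, so that all of Lemma \ref{lem_integral} applies.

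\subsection{Spectral data}
Write $D$ in real Weierstrass form $y^2=x^3+\alpha_1x+\alpha_2$. Projection from $O$ identifies $\PP^2\setminus\{O\}$ with the total space of $\cO_{\PP^1}(1)$, with base coordinate $x$ and tautological section $y$. On $D$, the section $y$ of $x^*\cO(1)$ has a simple pole at $O$ and simple zeros at the three points of order two.

Push $F\in M$ forward to $\PP^2$. The result avoids $O$. Then $V=(x_*F)(1)$ is a bundle of rank $d$ and degree $0$ on $\PP^1$, and multiplication by $y$ gives $\varphi:V\to V(1)$. The sheaf on $\PP^2$ is recovered as the cokernel of $\varphi-y:x^*V(-2)\to x^*V(-1)$.

\begin{lemma}\label{lem_spectral}
This identifies $M$ with the space of pairs $(V,\varphi)$ of rank $d$ and degree $0$ such that
\begin{equation}\label{eq_star}
\mathrm{coker}(\varphi-y)|_{D\setminus\{O\}}\simeq\bigoplus_{i=0}^N\cO_{p_i}^{\oplus a_i}.
\end{equation}
The involutions $c$ and $\iota$ become complex conjugation and $(V,\varphi)\mapsto(V^\vee,\varphi^t)$.
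\end{lemma}

\begin{proof}
Let $Y$ be the blow-up of $\PP^2$ at $p_0,\dots,p_N$, with the strict transform of $D$ removed. The curves of $B$ lift isomorphically to $Y$. Their lifts are all the compact divisors in $Y$ of class $dH-\sum_{i=0}^Na_iE_i$.

Choose local coordinates $(\xi,\eta)$ at $p_i$ with $D=\{\eta=0\}$. Over this neighbourhood, $Y$ is the chart obtained by adjoining $\xi/\eta$. So for $F\in M$ we have $\xi F\subset\eta F$, and $F/\eta F$ has length $a_i$. This is \eqref{eq_star}.

Conversely, assume \eqref{eq_star}. Then $\eta$ is injective on the pure sheaf $F=\mathrm{coker}(\varphi-y)$, and $\xi F\subset\eta F$. The operator $\xi/\eta$ makes $F$ a pure sheaf on $Y$, with compact support of the class above. By Lemma \ref{lem_integral} it is a point of $M$. Both constructions work in families. The description of $\iota$ is duality for the finite map $x:C\to\PP^1$.
\end{proof}

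\begin{definition}
A \emph{symmetric pair} consists of a bundle $\cV$ of rank $d$ and degree $0$ on $D$, a meromorphic automorphism $A$ of $\cV$, and an involution $\tau$ of $\cV$ lifting $z\mapsto-z$, such that:
\begin{itemize}
\item[i)] $\tau$ acts trivially on the four fixed fibres, and $\tau A\tau=A^{-1}$;
\item[ii)] $A$ is holomorphic and invertible outside the points $\pm p_i$, and at $p_i$ its Smith normal form is $\mathrm{diag}(z-p_i,\dots,z-p_i,1,\dots,1)$, with $a_i$ entries $z-p_i$;
\item[iii)] $A=-1$ at $O$, and $A=1$ at the three points of order two.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem_cayley}
The formulas $\cV=x^*V$ and $A=(\varphi-y)(\varphi+y)^{-1}$ give a bijection from $M$ to the set of isomorphism classes of symmetric pairs.
\end{lemma}

\begin{proof}
The involution $z\mapsto-z$ changes the sign of $y$, and the points $\pm p_i$ are distinct. So \eqref{eq_star} implies i)--iii).

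Conversely, take a symmetric pair. By i), $\cV$ descends to a bundle $V$ on $\PP^1$. The function $\det(1-A)$ is nonzero at $O$. Its only poles are at the points $-p_i$, of order at most $a_i$. It vanishes to order at least $d$ at each point of order two. Since $\sum a_i=3d$, these orders are exact and there are no other zeros. So $y^{-1}(1-A)$ is holomorphic and invertible outside $O$ and the $-p_i$.

Put $\varphi=y(1+A)(1-A)^{-1}$. Then
\[
\varphi+y=2y(1-A)^{-1},\qquad\varphi-y=A(\varphi+y).
\]
Thus $\varphi$ is regular outside $O$ and the $-p_i$. It is regular at $O$, because $1+A$ vanishes there. It is $\tau$-invariant, so it is regular at the $-p_i$ and descends to $V$. The second formula gives \eqref{eq_star} outside the $-p_i$. At $-p_i$, the map $\varphi-y$ is invertible, because $\varphi+y$ is invertible at $p_i$.
\end{proof}

\subsection{Monopoles}
Since $D(\RR)$ has two components, we can write $D=\CC/(\ZZ+iT\ZZ)$ with $T>0$ and real structure $z\mapsto\bar z$. With $z=t_1+it_2$, the pseudo-line is $\{t_2=0\}$ and the oval is $\{t_2=T/2\}$. Consider the flat torus
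\[
\TT=D\times\RR/T\ZZ
\]
with coordinates $(t_1,t_2,t_3)$. Its last two periods are equal. The finite set $Z=\{(\pm p_i,0)\}$ lies on the circle $t_2=t_3=0$. The two-tori
\[
\Pi_2=\{t_2=T/2\},\qquad\Pi_3=\{t_3=T/2\}\simeq D
\]
are disjoint from $Z$.

By a \emph{monopole} we mean a Hermitian bundle $(\cE,\sh)$ on $\TT\setminus Z$, with a unitary connection $\nabla$ and a skew-Hermitian endomorphism $\Phi$, which satisfies $F_\nabla=*\nabla\Phi$ and has Dirac singularities along $Z$. At distance $\rho$ from a point of $Z$, we have $\Phi=\frac{i}{2\rho}\mathrm{diag}(k_1,\dots,k_d)+O(1)$. The integers $k_j$ are the \emph{charges}.

The operators $\nabla_{\bar z}$ and $\nabla_3-i\Phi$ commute. Together they form the \emph{mini-holomorphic structure} $\db$ of the monopole, and $(\nabla,\Phi)$ is determined by $\db$ and $\sh$. The first operator makes $\cV=\cE|_{\Pi_3}$ a holomorphic bundle on $D$. Transport by the second around the $t_3$-circle is a meromorphic automorphism $A$ of $\cV$. The exponents of its Smith normal forms are the charges. The pair $(\cV,A)$ determines $(\cE,\db)$.

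Such a pair is \emph{stable} if every proper $A$-invariant subbundle has smaller slope. It is \emph{polystable} if it is a direct sum of stable pairs of equal slope. The slope is the usual one, because all points of $Z$ have the same coordinate $t_3$.

\begin{theorem}[{\cite[Theorem 1.1]{CH}, \cite[Theorems 1.2 and 1.6]{Mo}}]\label{thm_KH}
A pair $(\cV,A)$, with $A$ holomorphic and invertible outside the $\pm p_i$, comes from a monopole if and only if it is polystable of degree $0$. The monopole metric on $(\cE,\db)$ is then unique up to automorphisms of the pair.
\end{theorem}

Near a point of $Z$, pull back by the Hopf map from a ball in $\CC^2$. A monopole metric then extends smoothly to a bundle on the ball which depends only on $\db$ \cite[\S2]{Mo}. So if two monopoles have the same mini-holomorphic structure near $Z$, their metrics are mutually bounded.

\begin{definition}
Let $\cM$ be the set of isomorphism classes of the following data. The first datum is a monopole of rank $d$ with charges $\pm(1^{a_i},0^{d-a_i})$ at $(\pm p_i,0)$. The second is a unitary involution $\tau$ lifting $t\mapsto-t$, which preserves $\nabla$ and changes the sign of $\Phi$. We require that $\tau$ acts by $-1$ on the fibre at the origin, and by $+1$ on the fibres at the other seven fixed points.
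\end{definition}

\begin{proposition}\label{prop_bij}
The map $(\cE,\nabla,\Phi,\tau)\mapsto(\cV,A,\tau)$ induces a bijection $\cM\to M$.
\end{proposition}

\begin{proof}
The involution $t\mapsto -t$ reverses the direction of transport. So lifts of it to $(\cE,\db)$ correspond to lifts $\tau$ to $\cV$ with $\tau A\tau=A^{-1}$. Suppose that $2z=0$ and that $\tau$ is trivial at $(z,T/2)$. Then $\tau$ acts at $(z,0)$ by a conjugate of $A(z)^{-1}$. So the conditions at the eight fixed points are exactly those in the definition of a symmetric pair. By Theorem \ref{thm_KH}, an element of $\cM$ gives a symmetric pair.

It remains to show that a symmetric pair has a $\tau$-invariant monopole metric, unique up to a constant. By Lemma \ref{lem_integral}, the characteristic polynomial of $\varphi$ is irreducible over $\CC(x)$. If it stays irreducible over the quadratic extension $\CC(D)$, the pair is stable. Otherwise it has two distinct conjugate factors. Then there are exactly two proper invariant subbundles, $\cW$ and $\tau\cW$. The injection $\cW\oplus\tau\cW\to\cV$ shows that $\deg\cW\le0$, with equality only if it is an isomorphism.

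So either the pair is stable, or it is the sum of two non-isomorphic stable pairs of degree $0$ exchanged by $\tau$. In the first case the metric is unique up to a constant, and it is $\tau$-invariant because $\tau^2=1$. In the second case it is unique up to one constant on each summand, and $\tau$-invariance fixes their ratio.
\end{proof}

Let $R(t_1,t_2,t_3)=(t_1,-t_3,t_2)$. Let $\rho_2$ and $\rho_3$ be the reflections that change the sign of $t_2$ and of $t_3$. These three isometries of $\TT$ fix the origin and every point of $Z$, and they commute with $t\mapsto-t$.

The rotation $R$ preserves the orientation, so pullback by $R$ is a bijection of $\cM$. By Proposition \ref{prop_bij} it defines a bijection
\[
r:M\to M,\qquad r^4=\mathrm{id}.
\]
The reflection $\rho_j$ acts on $\cM$ by $(\cE,\nabla,\Phi)\mapsto\rho_j^*(\overline\cE,\overline\nabla,-\overline\Phi)$. The minus sign compensates for the change of orientation, and the complex conjugation restores the charges.

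\begin{lemma}\label{lem_conj}
The reflections $\rho_2$ and $\rho_3$ act on $M$ by $c$ and $\iota$ respectively. Consequently $r\circ c=\iota\circ r$.
\end{lemma}

\begin{proof}
The reflection $\rho_2$ is $(z,t_3)\mapsto(\bar z,t_3)$. Its action replaces $\nabla_{\bar z}$ and $\nabla_3-i\Phi$ by their complex conjugates. So it replaces $(\cV,A)$ by the conjugate pair.

For $\rho_3$, identify $\overline\cE$ with $\cE^\vee$. The reflection fixes $\Pi_3$ pointwise, so $\cV$ becomes $\cV^\vee$. Transport becomes the dual transport in the opposite direction, so $A$ becomes $A^t$. Lemmas \ref{lem_spectral} and \ref{lem_cayley} now give the first claim. The second follows from $\rho_2R=R\rho_3$.
\end{proof}

\subsection{Continuity}

\begin{proposition}\label{prop_cont}
The bijection $r$ is a homeomorphism.
\end{proposition}

\begin{proof}
As $r^4=\mathrm{id}$, it is enough to prove continuity. Let $(\cV_b,A_b)$ be the symmetric pairs of a local universal family on $M$, and let $b\to0$. Let $(\cE_b,\db_b,\sh_b)$ be their monopoles.

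\emph{Step 1: a common smooth bundle.} The matrix $A_b(p_i)$ has constant rank. Choose matrices $G'_b$, holomorphic in $b$ and with $G'_0=1$, that carry its kernel to that of $A_0(p_i)$. Then $G_b=A_b(A_0G_b')^{-1}$ is holomorphic and invertible near $p_i$, and $A_b=G_bA_0G_b'$. This identifies $(\cE_b,\db_b)$ with $(\cE_0,\db_0)$ near $(p_i,0)$, and by $\tau$ near $(-p_i,0)$.

Using a partition of unity, extend these identifications to $\tau$-equivariant smooth isomorphisms $\cE_b\simeq\cE_0$ that depend smoothly on $b$. Then $\db_b=\db_0$ on a fixed neighbourhood of $Z$, and $\db_b\to\db_0$ smoothly.

\emph{Step 2: convergence of the metrics.} Write $\sh_b=\sh_0k_b$. The endomorphism $k_b$ is positive and $\tau$-invariant. For each $b$, both $k_b$ and $k_b^{-1}$ are bounded. Scale $\sh_b$ so that $\sup\tr k_b=1$. Let $(\nabla^b,\Phi^b)$ be the connection and endomorphism determined by $\db_b$ and $\sh_0$. They satisfy the monopole equation up to an error that tends to $0$ uniformly.

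Monopoles are translation invariant Hermitian--Einstein connections on $\RR\times(\TT\setminus Z)$. So the identity \cite[Lemma 3.1]{Si} applies. As $k_b\le1$, it gives
\begin{equation}\label{eq_simpson}
\Delta\tr k_b\ge c_0\big(|\nabla^bk_b|^2+|[\Phi^b,k_b]|^2\big)-\kappa_b ,
\end{equation}
where $\Delta=\sum\partial_j^2$, the constant $c_0>0$ is fixed, and the constants $\kappa_b$ tend to $0$. We have used that $|\db_bk_b|$ controls both $|\nabla^bk_b|$ and $|[\Phi^b,k_b]|$, because $k_b$ is Hermitian.

The function $\tr k_b$ is bounded and $Z$ is finite, so \eqref{eq_simpson} holds on all of $\TT$ in the sense of distributions. Integrating it shows that $\nabla^bk_b$ and $[\Phi^b,k_b]$ tend to $0$ in $L^2$. Pairing it with a nonnegative Green function of $\TT$ shows that the mean of $\tr k_b$ is at least $1-O(\kappa_b)$.

By Rellich's theorem, any sequence $b\to0$ has a subsequence along which $k_b$ converges almost everywhere. The limit is parallel, commutes with $\Phi$ and $\tau$, and has trace $1$. So it is an endomorphism of the simple pair $(V_0,\varphi_0)$, and it equals $1/d$.

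The same argument for the dual bundles shows that $k_b^{-1}/\sup\tr k_b^{-1}\to1/d$ almost everywhere, along a further subsequence. Hence $\sup\tr k_b^{-1}\to d^2$. At every point we now have $\tr k_b\le1$ and $\tr k_b^{-1}\le d^2+o(1)$. By the equality case of the Cauchy--Schwarz inequality, $k_b\to1/d$ uniformly.

Hermitian--Einstein metrics that are uniformly bounded above and below satisfy interior estimates of all orders, by \cite[Proposition 1]{BS} and elliptic regularity. So the monopoles converge smoothly on compact subsets of $\TT\setminus Z$.

\emph{Step 3: the rotated pairs.} The pullbacks by $R$ converge in the same sense. Let $(\cV_b',A_b')$ be their pairs, and let $(V_b',\varphi_b')$ be the corresponding spectral data. The holomorphic structures of the $\cV_b'$ converge smoothly on $D$. The $A_b'$, and hence the $\varphi'_b$, converge locally uniformly outside a finite subset of $D$.

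For large $l$, the spaces $H^0(V_b'(l))$ of invariant holomorphic sections have constant dimension, and they admit convergent bases. So the $V'_b(l)$ converge as quotients of a trivial bundle on $\PP^1$. The $\varphi_b'$ are holomorphic, so they converge everywhere by the maximum principle. By Lemma \ref{lem_spectral}, $r(b)\to r(0)$ in $M$.
\end{proof}

\subsection{Parity}

\begin{proposition}\label{prop_parity}
For $F\in M(\RR)$ we have $h^0(r(F))\equiv o(F)\pmod2$.
\end{proposition}

\begin{proof}
The real structure of $F$ gives an antilinear involution $j$ of $(\cE,\db)$ that lifts $\rho_2$ and commutes with $\tau$. By uniqueness of the invariant metric, $j$ preserves $\sh$, and hence $\nabla$. Its fixed vectors form a real bundle of rank $d$ on $\Pi_2$. The origin is not on $\Pi_2$, so $\tau$ acts trivially at the four fixed points in $\Pi_2$. The real bundle therefore descends to a bundle $\cE_\RR$ on the sphere $\Pi_2/\pm$. We compute $w_2(\cE_\RR)\in\ZZ/2$ in two ways.

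First, $R$ identifies $\Pi_3/\pm=\PP^1$ with $\Pi_2/\pm$. Let $V'$ be the bundle on $\PP^1$ attached to $r(F)$. The symmetric bilinear form $\sh(\cdot,j\,\cdot)$ is parallel along $\Pi_2$. So it makes $V'$ a holomorphic orthogonal bundle, with real form $\cE_\RR$. By Grothendieck's theorem \cite{Gr}, $V'$ is an orthogonal sum of a trivial bundle and of hyperbolic bundles $\cO(l_a)\oplus\cO(-l_a)$ with $l_a>0$. Therefore
\[
w_2(\cE_\RR)\equiv\sum_al_a=h^0(V'(-1))=h^0(r(F)).
\]

Second, $\Pi_2=\partial L\times\RR/T\ZZ$. Trivialize the real part of $V$ over the interval $x(L)$. Transport in the direction $t_3$, starting from $t_3=T/2$, trivializes the real bundle over $\partial L\times(0,T)$. In this trivialization $\tau$ is the identity. So $\cE_\RR$ is trivialized outside an arc, the image of $\partial L\times\{0\}$.

Across this arc it is glued by the restriction of $A$ to one half of the oval. This is a loop in $GL_d(\RR)$, because $A=1$ at the two ends, and its stable class is $w_2(\cE_\RR)$. Now
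\[
A(z)=(\varphi-y)(z)\cdot(\varphi-y)(-z)^{-1}.
\]
So this class equals the class of $\varphi-y$ along the whole oval. Since $\varphi-y$ is a real resolution of $F$ near $L$, it is $o(F)$.
\end{proof}

Lemma \ref{lem_conj} and Propositions \ref{prop_cont} and \ref{prop_parity} prove Theorem \ref{thm_B}.

\section{Real rational curves from BPS polynomials at $q=-1$ and $q=\pm i$}

We now deduce the main theorem and illustrate it in low degrees.

\begin{proof}[Proof of Theorem \ref{thm_A}]
By Proposition \ref{prop_real} and Theorem \ref{thm_B},
\[
W^\pm_\beta=(-1)^{g_\beta}e(M(\RR)^\pm)=(-1)^{g_\beta}e(\Theta^\pm).
\]
By Theorem \ref{thm_C}, the sum of these two numbers is $BPS_\beta^{S_n}(-1)$ and their difference is $BPS_\beta^{S_n}(\pm i)$. By Proposition \ref{prop_real}, the sum is also $W^{S_n}_\beta$. The formula for $m_\beta\ge1$ follows from Lemma \ref{lem_immersed} and the last claim of Proposition \ref{prop_real}.
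\end{proof}

\begin{example}\label{ex_cubic}
Let $n=0$ and $\beta=3H$, so that $BPS_\beta=q^{-1}+10+q$. Here $M$ is a rational elliptic surface with the fibre $D$ removed. The locus $\Theta^-$ is the zero section, a copy of $\CC$. The locus $\Theta^+$ is a triple cover of $\CC$ with $12$ simple branch points, so $e(\Theta^+)=-9$. On the real side, $M(\RR)$ consists of the interior of $L$ and a surface with $e=-9$. Thus $W^+_\beta=9$ and $W^-_\beta=-1$, with sum $8$ and difference $10$.

The number of real rational cubics in the pencil is even, and so is any signed count of them. On the unit circle, $q^{-1}+10+q$ is an even integer only when $q^4=1$.
\end{example}

\begin{example}
Let $n=0$ and $\beta=4H$. By \cite[Theorem A]{AB}, $BPS_\beta$ is the Block--G\"ottsche polynomial
\[
q^{-3}+13q^{-2}+94q^{-1}+404+94q+13q^2+q^3 .
\]
Its values at $1$, $i$ and $-1$ are $620$, $378$ and $240$. So $W^+_\beta=309$ and $W_\beta^-=-69$, and our results give $e(\Theta^-)=69$.

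This can be checked directly. An odd theta characteristic on a quartic is a line $\ell$, together with a square root, up to sign, of the equation of the quartic on $\ell$. The restriction of the equation to $D$ is fixed, and it has $12$ zeros. So $\Theta^-$ maps, with affine lines as fibres, onto the set of lines $\ell$ with a square root up to sign on the scheme $\ell\cap D$. The lines that carry such a root fall into six strata:
\[
\begin{array}{l|r|c}
\text{lines}&e&\text{roots up to sign}\\\hline
\text{transverse, through no zero}&105&4\\
\text{transverse, through one zero}&-168&2\\
\text{through two zeros}&66&1\\
\text{simply tangent, through no zero}&-69&2\\
\text{flex tangents}&9&1\\
\text{through a zero and tangent elsewhere}&48&1
\end{array}
\]
The total is $420-336+66-138+9+48=69$.
\end{example}

\begin{example}
For $n=6$ and $\beta=2c_1(S_6)$, the polynomial computed in \cite{AB} is
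\[
q^{-4}+13q^{-3}+100q^{-2}+547q^{-1}+1918+547q+100q^2+13q^3+q^4 .
\]
Its value at $q=i$ is $1720$. So the Welschinger invariant $1000$ splits as $W^+_\beta=1360$ and $W^-_\beta=-360$.
\end{example}

\end{document}
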